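\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbf U}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\W}{\mathbb W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathsf P}
\newcommand{\sg}{\mathsf g}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Prandtl expansions with separation bubbles]{Steady Prandtl Boundary Layer Expansions\\ with Separation Bubbles}
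\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the steady Prandtl expansion, to every order and on intervals of any length, for smooth boundary layers which separate, flow backward and reattach any finite number of times. The wall is a smooth curve, the outer flow is irrotational, and there is no external force. The main hypothesis is that the velocity profiles are convex on the line where they change sign. The wall shear may have zeros of any finite order. As a consequence we obtain steady no-slip Navier--Stokes flows with closed separation bubbles, of length of order one and height of order $\sqrt\e$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a smooth plane curve. On one side of $\Gamma$ we study the steady Navier--Stokes system
\begin{equation}\label{NS}
\U^\e\cdot\nabla\U^\e-\e\Delta\U^\e+\nabla p^\e=0,\qquad \operatorname{div}\U^\e=0,\qquad \U^\e|_\Gamma=0,
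\end{equation}
as $\e\to0$. The outer flow $\U^e$ is a smooth irrotational Euler flow, tangent to $\Gamma$ and nowhere zero. Its potential $x$ and its stream function $Y$ are conformal coordinates. We let them range over $I_*\times[0,Y_0]$, where $I_*$ is a bounded open interval and $\Gamma=\{Y=0\}$. Put $J=|\U^e|^2$, and extend $\log J$ to all $Y\ge0$ as a smooth function vanishing for large $Y$.

Set
\[
h=\sqrt\e,\qquad y=Y/h,\qquad \Delta_h=h^2\p_x^2+\p_y^2,
\]
and write the stream function of $\U^\e$ as $h\psi(x,y)$. With $J=J(x,hy)$, system \eqref{NS} becomes
\begin{equation}\label{NSpsi}
\cN(\psi):=J^{-1}(\psi_y\p_x-\psi_x\p_y-\Delta_h)(J\Delta_h\psi)=0,\qquad \psi|_{y=0}=\psi_y|_{y=0}=0.
\end{equation}
For $h=0$ one integration gives the Prandtl equations for $[u,v]=[\psi^0_y,-\psi^0_x]$:
\begin{equation}\label{Pr}
\left\{\begin{aligned}
&uu_x+vu_y-u_{yy}+b(x)(u^2-1)=0,\qquad u_x+v_y=0,\\
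&u|_{y=0}=v|_{y=0}=0,\qquad u|_{y\to\infty}=1,
\end{aligned}\right.
\end{equation}
where $b=\frac12\p_x\log J(x,0)$. Here $u$ is the usual Prandtl velocity divided by the outer speed, and $b<0$ means an adverse pressure gradient. The wall shear is
\[
\tau(x)=u_y(x,0).
\]

The steady Prandtl expansion was justified by Guo and Nguyen \cite{GN} over a moving plate, by G\'erard-Varet and Maekawa \cite{GM} for forced shear layers, and by Guo and Iyer \cite{GI} on a short wall at rest. Gao and Zhang \cite{GZ1} estimated the quotient of the stream function by the approximate velocity, and reached long walls for a class of monotone layers. In \cite{GZ2}, which is our starting point, they treated non-shear outer flows on short walls. Iyer and Masmoudi \cite{IM1} obtained a result global in $x$ near the Blasius flow. Convergent channels and axisymmetric flows are studied in \cite{GX} and \cite{GLMZ}. All these works concern attached layers, and their estimates use the sign of the tangential velocity.

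Prandtl's theory was meant above all to explain separation. Under a prescribed adverse pressure, a solution of \eqref{Pr} may end in Goldstein's singularity \cite{Go}; see \cite{DM,SWZ}, and \cite{DGIM} for other separation laws. Catherall and Mangler \cite{CM} found numerically that, for suitable pressures, the layer instead separates smoothly and reattaches, enclosing a thin eddy. Solutions of \eqref{Pr} with backflow have been analysed by Iyer and Masmoudi \cite{IM2} and by Dalibard, Marbach and Rax \cite{DMR}. We know of no earlier derivation from \eqref{NS} of a Prandtl layer containing such a bubble.

We call a profile $U(y)$ with $U(0)=0$ and $U(\infty)=1$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(a)] $U'(0)>0$, and $U>0$ for $y>0$;
\item[(b)] $U'(0)=0$, $U''(0)>0$, and $U>0$ for $y>0$;
\item[(c)] $U'(0)<0$, $U$ has exactly one positive zero $y_c$, and $U''(y_c)>0$.
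\end{itemize}
In case (c) the sign changes at $y_c$, so $U'(y_c)>0$. We assume that $u$ is a smooth solution of \eqref{Pr} on $I_*\times[0,\infty)$ such that
\begin{equation}\label{H}
\begin{aligned}
&\text{$u-1$ and its derivatives decrease rapidly in $y$, locally uniformly in $x$;}\\
&\text{every profile $u(x,\cdot)$ is admissible;}\\
&\text{$\tau$ has no zero of infinite order.}
\end{aligned}
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{H}. Let $I\subset I_*$ be any compact interval, $\Omega=I\times\R_+$, and $N\ge6$. Let $\psi^a$ be the Prandtl expansion of Lemma \ref{approx}, of sufficiently high order. For all small $\e$, problem \eqref{NSpsi} has a smooth solution in $\Omega$ with
\[
\|\psi-\psi^a\|_{H^N(\Omega)}\le\e^N .
\]
In particular $\|\psi_y-u\|_{C^3(\Omega)}\le C\sqrt\e$, and the corresponding solution of \eqref{NS} satisfies
\begin{equation}\label{rate}
\Big|\U^\e-u\Big(x,\frac Y{\sqrt\e}\Big)\U^e\Big|\le C\sqrt\e\qquad\text{on }I\times[0,Y_0].
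\end{equation}
\end{theorem}

\begin{theorem}\label{bubbles}
For every $N\ge1$ there are a smooth wall $\Gamma$ and an outer flow $\U^e$, independent of $\e$, with the following property. For all small $\e$, system \eqref{NS} has a solution satisfying \eqref{rate} whose wall shear has exactly $2N$ zeros $x_1^\e<\dots<x_{2N}^\e$ in $I$. They are simple, and converge at rate $\sqrt\e$ to distinct points. A streamline leaves the wall at $x^\e_{2j-1}$ and returns to it at $x^\e_{2j}$. The region under it has height comparable to $\sqrt\e$, and contains closed streamlines and backflow of speed at least $c>0$, with $c$ independent of $\e$.
\end{theorem}

Theorem \ref{main} places no restriction on the length or strength of the backflow. For instance, it applies on any compact interval to the rapidly converging reversed Falkner--Skan layers \cite{St,Has}. Indeed, these solve $f'''+ff''+\beta(1-f'^2)=0$ with $\beta<0$, so $f'''=-ff''-\beta>0$ where $f'$ changes sign.

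The condition $U''(y_c)>0$ holds automatically near a point of type (b). If it first fails further along the line $u=0$, then $U''(y_c)=0$ there. By Sturm's theorem $-\p_y^2+U''/U$ then has a negative Dirichlet eigenvalue, which is a stationary neutral mode of Rayleigh's equation. So in a bubble the condition expresses the absence of such modes.

The result has three limitations. Layers with Goldstein's singularity are not covered. The outer flow is irrotational, whereas \cite{GZ2} allows vorticity. Finally, we do not prescribe the velocity on the artificial part of the boundary; it agrees there with the expansion up to $O(\e^N)$.

The proof has three ingredients. First, the quotient multiplier $\phi/u$ of \cite{GZ1,GZ2}, which goes back to \cite{GI}, is singular on the line $u=0$. We replace it by
\[
M\phi=\frac{2\tau\phi-m\,(u\Delta_h\phi-u_{yy}\phi)}{u},
\]
with a weight $m>0$ which removes this singularity. For $u=\tau y+y^2/2$ one gets $M\phi=2\phi/y-y\Delta_h\phi$, whatever the sign of $\tau$. On the line $u=0$ the weight is a multiple of $1/u_{yy}$, as in the classical arguments of Rayleigh and Arnold.

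Second, by Prandtl's transposition principle $A(x)u$ solves the linearized Prandtl equation. The no-slip condition does not control $A$ where $\tau=0$. We estimate instead the pressure $h|D|A$ induced in the outer flow, as in the formal theory of marginal separation \cite{Ru,SSK}. In $H^s_x$ the energy flux of this mode is proportional to $(s+1)\tau'$, so it has opposite signs at separation and at reattachment. We therefore work in $H^{-1}_x$, where it vanishes up to a smoothing operator.

Third, the correctors must satisfy finitely many solvability conditions. We meet them by adding $O(\sqrt\e)$ potential flows to the outer flow. That this is possible follows from duality and unique continuation.

Section 2 builds the expansion. Section 3 inverts the linearized operator, and Section 4 proves the theorems. The two results on the Prandtl equations that we use are proved in the Appendix.

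\section{Construction of the approximate solution}

{\bf Notation.} From now on $\nabla=(h\p_x,\p_y)$ and $\Delta=\Delta_h$. Constants do not depend on $h$. We put $\la y\ra=1+y$ and $\rho=1-e^{-y}$. The function $0\le\theta\le1$ is an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We write $y\theta$ for $y\theta(y)$. ``Over $I$'' means on $I\times\R_+$.

A function is \emph{antiperiodic of scale $\ell$} if $f(x+\pi\ell)=-f(x)$. Its frequencies $k$ are odd multiples of $1/\ell$, so $\|f\|\le\ell\|f_x\|$. Here $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2$, with $x$ in an interval of length $\pi\ell$. Fix $T$ with $\pi T>|I_*|$. Functions compactly supported in $I_*$ are regarded as antiperiodic of scale $T$. With $D=-i\p_x$, let
\[
S_y=e^{-h|D|y}
\]
be the harmonic extension. A \emph{control} is a smooth antiperiodic function $a(x)$ of scale $T$ which vanishes on $I_*$.

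We denote by $\cS$ the smooth functions of $(x,y)$ which decrease rapidly in $y$ with all derivatives. We denote by $\cT$ the larger Fr\'echet space with norms $\|\la y\ra^j\rho^{1/2}\p_x^jF\|$, $j\ge0$.

\subsection{The expansion}
The linearization of \eqref{Pr} is
\[
\cP\f=u\f_{xy}+u_x\f_y+v\f_{yy}-u_y\f_x-\f_{yyy}+2bu\f_y .
\]
Differentiating \eqref{Pr} in $y$ gives $\cP u=0$. Using \eqref{Pr} once more, we find
\begin{equation}\label{quot}
\cP(uG)=u^2V_x-uV_{yy}+(uv-3u_y)V_y+(2b-u_{yy})V,\qquad V=G_y .
\end{equation}
For a function $P(x)$ put
\[
\cP(\f,P)=\cP\f-(u^2-1)P_x+u_{yy}P .
\]
By \eqref{quot}, this differs from $\cP(\f-yuP)$ by a function of $x$ alone.

\begin{proposition}\label{linPr}
Let $I\subset I_*$ be a compact interval. There is a continuous linear map $F\mapsto(\f,a)$ on $\cT$, with $a$ in a finite-dimensional space of controls and $\f_y,\f_{yy},\f_{yyy}\in\cT$, such that $\f=\f_y=0$ at $y=0$ and
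\[
\cP(\f,|D|a)=F\quad\text{over }I .
\]
If $F\in\cS$, then $\f_y\in\cS$ over $I$.
\end{proposition}

The proof is in Appendix A. Given such a pair, let $A=\f(x,\infty)$ and define its \emph{lift}
\begin{equation}\label{lift}
\phi=(\f-uA)+u\,S_y(A+h^{-1}a).
\end{equation}
Over $I$ the lift satisfies the no-slip condition exactly, and
\begin{equation}\label{Taylor}
S_y(A+h^{-1}a)=A-y|D|a+O(h\la y\ra^2)
\end{equation}
with all derivatives.

\begin{lemma}\label{approx}
Let $I^a\subset I_*$ be a compact interval and $r\ge1$. Let $d$ be smooth and equal to $\int_0^\infty(1-u)\,dy$ on $I^a$. There are lifts $\phi_j$ of pairs independent of $h$ such that
\[
\psi^a=\psi^0+u\,(d-S_yd)+\sum_{j=1}^{r-1}h^j\phi_j
\]
satisfies, over $I^a$, the no-slip condition and $\cN(\psi^a)=O(h^r)$ in $\cS$. Moreover $\psi^a_y-u=O(h)$ and $\psi^a_x=O(1)$, uniformly and with all derivatives.
\end{lemma}

\begin{proof}
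Any such sum has the form
\begin{equation}\label{form}
\psi^a=y+\mathcal G(x,hy;h)+\Sigma(x,y;h).
\end{equation}
Here $\mathcal G$ is polynomial in $h$, and harmonic and bounded with all derivatives in $(x,Y)$. The function $\Sigma$ is smooth in $h\in[0,1]$ with values in $\cS$. Since $\Delta\psi^a=\Delta\Sigma$, the residual $\cN(\psi^a)$ is also smooth in $h$ with values in $\cS$. It vanishes at $h=0$ by \eqref{Pr}.

Suppose it equals $-h^j\p_yF+O(h^{j+1})$ with $F\in\cS$. Let $\phi_j$ be the lift of the pair given by Proposition \ref{linPr}. By \eqref{Taylor}, $\phi_j=\f-yu|D|a+O(h)$ locally. Adding $h^j\phi_j$ therefore removes the coefficient of $h^j$. The last assertion follows from \eqref{form}.
\end{proof}

\subsection{The linearized operator}
Let $L=\cN'(\psi^a)$. By \eqref{form} and $\psi^a_y-u=O(h)$,
\begin{equation}\label{L}
L\phi=\p_x(u\Delta\phi-u_{yy}\phi)-\Delta^2\phi+c_1\cdot\nabla\Delta\phi+c_2\Delta\phi+c_3\cdot\nabla\phi+c_4\phi .
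\end{equation}
Here $c_3,c_4$ are bounded in $\cS$. Each of $c_1,c_2$ is the sum of such a function and a function $c(x,hy)$, with $c$ and its derivatives bounded.

For $H=S_yA$ we have $\Delta(uH)=H\Delta u+2\nabla u\cdot\nabla H$. Hence
\begin{equation}\label{LH}
L(uH)=\p_x(eH_y)+k_0\,hH+\sum_{1\le|\gamma|\le2}k_\gamma\nabla^\gamma H,\qquad e:=(u^2)_y,
\end{equation}
with all $k_\gamma$ bounded in $\cS$. For $k_0=h^{-1}Lu$ this holds because $Lu=\p_y\cP u=0$ when $h=0$.

\section{Estimates of the remainder}

The main estimate is the following.

\begin{proposition}\label{Prop}
There is an absolute constant $N_0$ with the following property. Let $I$ be a compact interval in the interior of $I^a$, and $\Omega=I\times\R_+$. For small $h$ there is a linear map $f\mapsto\phi$ on $L^2(\Omega)$ such that
\[
L\phi=f,\qquad \phi|_{y=0}=\phi_y|_{y=0}=0,\qquad \|\phi\|_{H^4(\Omega)}\le Ch^{-N_0}\|f\|_{L^2(\Omega)} .
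\]
\end{proposition}

We work with antiperiodic pairs $z=(\f(x,y),P(x))$ such that $\f|_{y=0}=0$, and we identify $\f$ with $(\f,0)$. Define
\[
\cE(z)=\|\nabla\f\|+\|\nabla^2\f\|+\|P\|,\qquad \|z\|_\X=\|\rho^{1/2}\nabla^3\f\|+\cE(z),\qquad \|\chi\|_\W=\|\rho^{-1/2}\nabla\chi\|,
\]
where $\chi|_{y=0}=0$. Let $\Y$ be the dual of $\W$. It consists of the distributions $\nabla\cdot F$ with $\rho^{1/2}F\in L^2$. For $s\in\mathbb Z$, the norms $\cE_s$, $\X^s$, $\Y^s$ are obtained by applying $\p_x^s$ first.

On one Fourier mode these are norms of functions of $y$, depending on $\alpha=h|k|$. They satisfy
\begin{equation}\label{elem}
\begin{gathered}
\|\rho^{1/2}\nabla^3\f\|\lesssim\|\rho^{1/2}\nabla\Delta\f\|,\qquad \alpha\|\nabla^2\f\|^2\lesssim\|\f\|_\X^2,\\
\|\nabla^2\f\|\le\delta\|\f\|_\X+C_\delta\|\nabla\f\|\qquad(\delta>0).
\end{gathered}
\end{equation}
Indeed, $\rho$ is concave, so testing $\Delta\f$ with $\rho\bar\f$ gives $\alpha\|\rho^{1/2}\nabla\f\|\le\|\rho^{1/2}\Delta\f\|$. This implies the first inequality. Since $1=\rho+\rho'$, we have $\|f\|^2\le\|\rho^{1/2}f\|^2+2\|\rho^{1/2}f\|\|\rho^{1/2}f_y\|$. Taking $f=\nabla^2\f$ gives the second inequality. It also gives the third, because $\|\rho^{1/2}\nabla^2\f\|^2\lesssim\|\nabla\f\|\|\f\|_\X$ by an integration by parts.

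Put
\[
\cR z=u\Delta\f-u_{yy}\f-e\,S_yP,\qquad L_0z=\p_x\cR z-\Delta^2\f .
\]
If $P=h|D|A$, then \eqref{L} and \eqref{LH} read
\begin{equation}\label{split}
L(\f+uS_yA)=L_0z+\cB z,
\end{equation}
where $\cB$ collects the terms with $c_j$ and $k_\gamma$.

To localize near $x_0$, fix a smooth $\pi$-periodic $\Theta$ with $\Theta(t)=t$ for $|t|\le1$. The \emph{fold} of a coefficient $c$ is $c(x_0+\ell\Theta((x-x_0)/\ell),y)$. It equals $c$ for $|x-x_0|\le\ell$. Its Fourier coefficients satisfy
\begin{equation}\label{fold}
\sum_k|k|(1+\ell|k|)^j|\hat c_k|\le C_j,
\end{equation}
uniformly in $\ell$. So multiplication by a fold is bounded in each norm $\|\p_x^s\cdot\|$. Its commutator with a Fourier multiplier is bounded in these norms by $C_s$ times the Lipschitz constant of the symbol. Using also Hardy's inequality, we get for folded coefficients and $h\le\ell$
\begin{equation}\label{lower}
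\|\cR z\|_{\Y^s}+\|[\p_x,\cR]z\|_{\Y^s}+\|\cB z\|_{\Y^s}\le C_s\cE_s(z),
\end{equation}
provided the spectrum of $P$ lies in $h|k|\le2$. The constant does not depend on $\ell$.

\subsection{The multiplier}
Fix an admissible $U_0$, with $U_0-1$ smooth and rapidly decreasing. Let $|U|_*=\max_{j\le8}\sup\la y\ra^8|U^{(j)}|$. Let $\cU$ be a small closed ball around $U_0$ for this norm, among the profiles vanishing at $0$. All its members are admissible. Fix $y_0\ge1$ such that they exceed $1/2$ on $[y_0,\infty)$.

For $U\in\cU$ let $\tau=U'(0)$. According as $U_0$ is of type (a), (b) or (c), set
\[
m=\rho,\qquad m=(1-\vartheta)\rho+2\vartheta\,\frac{U/y-\tau}{U''},\qquad m=(1-\vartheta)\rho-\vartheta\,\frac{2\tau}{U''} .
\]
The cutoff $0\le\vartheta\le1$ has small support. It equals $1$ near $y=0$ in case (b), and near $y_c$ in case (c). We shrink $\cU$ so that all positive zeros of its members lie inside this region. Define $n=(2\tau+mU'')/U$. Where $\vartheta=1$ we have $n=2/y$ in case (b) and $n=0$ in case (c). Taylor expansion at $y=0$ shows that in all cases
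\[
m\simeq\rho,\qquad m'(0)=1,\qquad n=\frac2y+\tilde n,\qquad\tilde n(0)=0 .
\]
The derivatives of $m$ and $\tilde n$ of order $j\le3$ are $O(\la y\ra^{-j})$, and they depend on $U$ in a Lipschitz way. We define
\begin{equation}\label{M}
M\f=-m\Delta\f+n\f,\qquad\text{so that}\qquad uM\f=2\tau\f-m\cR\f .
\end{equation}

\begin{lemma}\label{visc}
Let $u$ be a fold with profiles in $\cU$, and $h\le\ell$. If $\f=\f_y=0$ at $y=0$, then
\[
\|M\f\|_\W\lesssim\|\f\|_\X,\qquad \la\Delta^2\f,M\f\ra\ge c\|\f\|_\X^2-C\cE(\f)^2 .
\]
For $h=0$ this holds for each $x$ separately and for every profile in $\cU$.
\end{lemma}

\begin{proof}
Let $w=\Delta\f$ and $G=\f/y$, so that $w=y\Delta G+2G_y$. On the wall $G=0$ and $w=2G_y$. Integration by parts gives
\begin{align*}
-\la\Delta w,mw\ra&=\int m|\nabla w|^2-\frac12\int_{y=0}w^2-\frac12\int w^2\Delta m,\\
2\la\Delta w,G\ra&=2\int_{y=0}wG_y+2\la w,\Delta G\ra=2\int y(\Delta G)^2+\frac12\int_{y=0}w^2,\\
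\la\Delta w,\tilde n\f\ra&=\la w,\Delta(\tilde n\f)\ra=O(\cE^2).
\end{align*}
The two boundary terms cancel. With \eqref{elem} we obtain the lower bound.

For the upper bound, only the part $2G-yw$ of $M\f$ in $y<1$ needs comment. Its $y$-derivative is $-yw_y-y\Delta G$. Since $G_{yy}=\int_0^1t^2\f_{yyy}(ty)\,dt$, the norm $\|y^{1/2}G_{yy}\|$ is controlled. On each Fourier mode, Hardy's inequality and \eqref{elem} bound what remains:
\[
\alpha^2\|y^{-3/2}\f\|^2+\alpha^4\|y^{-1/2}\f\|^2\lesssim\alpha^2\|\f_{yy}\|\|\f_y\|+\alpha^4\|\f_y\|\|\f\|\lesssim\alpha\|\nabla^2\f\|^2\lesssim\|\f\|_\X^2 .\qedhere
\]
\end{proof}

The term $\cE$ is controlled by the inviscid operator.

\begin{lemma}\label{Ray}
Let $\delta>0$. For all $U\in\cU$, $\alpha\ge0$, $P\in\mathbb C$ and $\f(y)$ with $\f(0)=0$,
\[
\cE(z)\le\delta\|z\|_\X+C_\delta\Big(\|\cR z\|_\Y+\big|\theta(\alpha)\f(y_0)-(1-\theta(\alpha))P\big|\Big),
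\]
where $\cR z=U(\f''-\alpha^2\f)-U''\f-(U^2)'e^{-\alpha y}P$.
\end{lemma}

\begin{proof}
By \eqref{elem} it suffices to bound $\|\nabla\f\|+|P|$. Suppose this quantity equals $1$ along a sequence $(U_j,\alpha_j,z_j)$, while $\|z_j\|_\X$ is bounded and the bracket tends to $0$. Then $\alpha_j$ is bounded, since $\alpha\|\nabla\f\|\le\|\nabla^2\f\|$. We pass to a limit $(U,\alpha,\f,P)$, with $\f_j\to\f$ in $C^1_{loc}[0,\infty)$. The limit lies in $C^2(0,\infty)$, and the bracket vanishes for it.

If $\alpha=0$, then $U\f'-U'\f-(U^2-1)P$ is constant and square integrable, hence zero. At $y=0$ this gives $P=0$. So $\f$ is a multiple of $U$, and $\f(y_0)=0$ gives $\f=0$.

If $\alpha>0$, then $\phi=\f+\alpha^{-1}PUe^{-\alpha y}$ solves $U(\phi''-\alpha^2\phi)=U''\phi$. If $U$ has a zero $y_c>0$, then $\phi(y_c)=0$ because $U''(y_c)\neq0$. Let $Q=U\phi'-U'\phi$. Where $U\ne0$,
\[
\operatorname{Re}(Q\bar\phi/U)'=|Q/U|^2+\alpha^2|\phi|^2 .
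\]
The function $Q\bar\phi/U$ tends to $0$ at $y_c$ and at infinity. It does so at $0$ too, since $Q=O(y^2)$ and $\phi/U=O(1/y)$. Hence $\phi=0$. The relation at $y_0$ becomes
\[
P\big(\theta(\alpha)\alpha^{-1}U(y_0)e^{-\alpha y_0}+1-\theta(\alpha)\big)=0,
\]
so $P=0$ and $\f=0$.

Finally, test $\cR z_j$ with $(1-\theta(y/y_0))\bar\f_j/U_j$, which is bounded in $\W$. By local convergence and the decay of $U_j'$ and $U_j''$, we get $\int(1-\theta(y/y_0))|\nabla\f_j|^2\to0$. Thus $\|\nabla\f_j\|+|P_j|\to0$, a contradiction.
\end{proof}

\subsection{The local problem}
In this subsection $u$ is folded at $x_0$, and $U_0=u(x_0,\cdot)$. Let $\cH=-\p_x|D|^{-1}$ be the Hilbert transform, and let $\Pi_\pm$ project on positive and negative frequencies. Put
\[
\tau^\sharp=\Pi_+\tau\Pi_++\Pi_-\tau\Pi_- .
\]
This operator is symmetric and commutes with $\cH$. The difference $\tau-\tau^\sharp$ only connects frequencies of opposite signs. By \eqref{fold} it is therefore smoothing, and
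\begin{equation}\label{Hankel}
\|\p_x(\tau-\tau^\sharp)P\|\lesssim\|P\|\quad\text{uniformly in }\ell .
\end{equation}
Write $g=\f_y|_{y=0}$. Besides $\f|_{y=0}=0$, we impose
\begin{align}
&h|D|g+\tau^\sharp P=0,\label{C1}\\
&\theta(hD)\f(\cdot,y_0)=(1-\theta(hD))P.\label{C2}
\end{align}
Condition \eqref{C1} is the no-slip condition for $\p_xz$, up to a smoothing operator. Condition \eqref{C2} fixes the splitting $\f+uS_yA$, and confines the spectrum of $P$ to $h|k|\le2$.

\begin{lemma}\label{local}
Let $\delta>0$, let $\ell$ be small enough, and $0<h\le\ell$. For $f\in\Y$, the equation $L_0z=f$ has a solution satisfying \eqref{C1} and \eqref{C2}, linear in $f$, with
\[
\|z\|_\X\le C\|f\|_\Y,\qquad\cE(z)\le\delta\|f\|_\Y .
\]
\end{lemma}

\begin{proof}
We first prove the estimate for $\f\in H^4$. All constants are independent of $\ell$. Put $\sP=S_yP$, $\sg=S_yg$, and
\[
\sigma=h|D|g+\tau P=(\tau-\tau^\sharp)P .
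\]
By the trace inequality, \eqref{C1} and \eqref{Hankel}, we have $\|(1+h|D|)^3g\|+\|\sigma_x\|\lesssim\cE$. We test the equation with
\[
\chi=M\f+2mu_y\sP-2\sg-2\sigma y\theta .
\]
On the wall $M\f=2g$ and $(M\f)_y=0$. Hence $\chi=\chi_y=0$ there.

\emph{The viscous term.} Let $\f_0=\f-gy\theta$ and $\chi_1=\chi-M\f_0$. Since $\nabla\chi_1$ vanishes on the wall, Hardy's inequality gives
\[
\|\chi_1\|_\W\lesssim\|\nabla\chi_1\|+\|\p_y\nabla\chi_1\|_{L^2(y<1)}\lesssim\cE .
\]
Here we used $\|\nabla\sg\|^2=\la h|D|g,g\ra$. Also $\|gy\theta\|_\X\lesssim\cE$. Lemma \ref{visc} for $\f_0$ now yields
\begin{equation}\label{v}
\|\chi\|_\W\lesssim\|z\|_\X,\qquad\la\Delta^2\f,\chi\ra\ge c\|z\|_\X^2-C\cE^2 .
\end{equation}

\emph{The transport term.} We claim that
\begin{equation}\label{t}
\la\p_x\cR z,\chi\ra\equiv0,
\end{equation}
where $\equiv$ means equality up to $O(\cE^2)$. The contribution of $\sigma y\theta$ is negligible once $\p_x$ is moved onto $\sigma$.

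Let $w=\Delta\f$. Since $nu-mu_{yy}=2\tau$, integration by parts gives
\[
\la\p_x\cR\f,M\f\ra\equiv-2\la\tau w,\f_x\ra-\la un_xw,\f\ra\equiv\int\tau'\big(2h^2\f_x^2-|\nabla\f|^2\big)\equiv0 .
\]
Likewise $\la\p_x(e\sP),mu_y\sP\ra\equiv0$. By $e=2uu_y$ and \eqref{M},
\begin{equation}\label{cross}
\begin{aligned}
\la\p_x\cR\f,2mu_y\sP\ra-\la\p_x(e\sP),M\f\ra
&\equiv-\la\cR\f,2mu_y\sP_x\ra-\la2u_y\sP_x,2\tau\f-m\cR\f\ra\\
&=-4\la\tau u_y\sP_x,\f\ra .
\end{aligned}
\end{equation}
Since $\sg$ is harmonic,
\[
-2\la\p_x\cR\f,\sg\ra=2\la\f,\,2u_y\sg_{xy}+2h^2u_x\sg_{xx}+h^2u_{xx}\sg_x\ra\equiv4\la\f,u_y\sg_{xy}\ra .
\]
Now $\sg_y=\tau\sP+[S_y,\tau]P-S_y\sigma$. The $x$-derivative of the last two terms is $O(\la y\ra\|P\|)$ in $L^2_x$. So this contribution cancels \eqref{cross}.

There remains $2\la\p_x(e\sP),\sg\ra$. By \eqref{C1}, $g_x=h^{-1}\cH\tau^\sharp P$, so this term equals
\[
-\frac2h\int_0^\infty\la S_ye\,S_yP,\cH\tau^\sharp P\ra_{L^2_x}\,dy .
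\]
Write $S_{2y}=1-2hy\Lambda_y$. The symbol of $\Lambda_y$ is even, $1$-Lipschitz and zero at the origin. As operators on $L^2_x$,
\[
S_ye\,S_y=e-2hy\,e\Lambda_y+O(h\la y\ra^{-2}).
\]
We have $\int e\,dy=1$, and $\cH\tau^\sharp$ is skew. So the first term contributes exactly zero. By \eqref{Hankel}, the rest is
\[
\equiv4\int_0^\infty y\,\la\tau e\Lambda_yP,\cH P\ra_{L^2_x}\,dy .
\]
Symmetrize this quadratic form in Fourier variables. Since
\[
|\Lambda_y(j)\operatorname{sgn}k-\Lambda_y(k)\operatorname{sgn}j|\le|j-k|,
\]
it is $O(\|P\|^2)$ by \eqref{fold}. This proves \eqref{t}.

\emph{Conclusion.} By \eqref{v} and \eqref{t}, $\|z\|_\X\lesssim\|f\|_\Y+\cE$. The equation gives
\[
\|\cR z\|_\Y\le\ell\|\p_x\cR z\|_\Y\lesssim\ell(\|f\|_\Y+\|z\|_\X).
\]
Replacing $u$ by $U_0$ changes $\cR z$ by $O(\ell\cE)$ in $\Y$. So Lemma \ref{Ray} and \eqref{C2} give, for any $\delta'>0$,
\[
\cE\le\delta'\|z\|_\X+C_{\delta'}\ell\,(\|f\|_\Y+\|z\|_\X).
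\]
Both estimates follow on choosing $\delta'$ and then $\ell$ small.

For fixed $h$, the unknown $P$ and the equation \eqref{C2} lie in the same finite-dimensional space. Up to compact terms, the rest of the problem is the Dirichlet problem for $\p_x\Delta-\Delta^2:H^4\to L^2$, which is uniquely solvable. The index is thus zero, and uniqueness gives existence for $f\in L^2$. We conclude by density.
\end{proof}

The next lemma makes the commutators with cutoffs small. Let $\Pi_R=1-\theta(D/R)$.

\begin{lemma}\label{tail}
Fix a small $\ell$ and $\delta>0$. If $R$ is large, $h$ is small and $z$ satisfies \eqref{C2}, then
\[
\cE(\Pi_Rz)\le\delta\big(\|z\|_\X+\|\p_x\cR z\|_\Y\big).
\]
\end{lemma}

\begin{proof}
Normalize the bracket to $1$ and let $z'=\Pi_Rz=(\f',P')$. Commutators of $\Pi_R$ with the coefficients are $O(1/R)$. Therefore $\|\cR z'\|_\Y+\|h\f'\|\lesssim1/R$.

Take a periodic partition $\sum\vartheta_j(x)^2=1$ by functions supported in intervals of length $\ell'$. Apply Lemma \ref{Ray} to $\vartheta_jz'$, with the profile frozen at a point of the support. Freezing costs $C\ell'\cE(\vartheta_jz')$. The commutators of $\vartheta_j$ and $u$ with $h^2\p_x^2$, and of $\vartheta_j$ with $S_y$ and $\theta(hD)$, cost $C_{\ell'}(h+\|h\f'\|)$. Summing the squares, we get
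\[
\cE(z')\le C\delta'+C_{\delta'}\big(\ell'\cE(z')+C_{\ell'}(h+R^{-1})\big).
\]
Choose $\delta'$, then $\ell'$, and then $R$ and $h$.
\end{proof}

\subsection{Sources which are smooth in $x$}

\begin{lemma}\label{smooth}
Let $I$ be a compact interval in the interior of $I^a$, and let $f$ be bounded in every $\Y^s$. There is $\phi$, linear in $f$, with $\|\phi\|_\X\lesssim h^{-1}$, such that over $I$ the no-slip condition holds and $L\phi=f+hf'$. Here $f'$ is bounded in every $\Y^s$.
\end{lemma}

\begin{proof}
All bounds below hold with any number of $x$-derivatives. Let $\kappa(x)$ be supported in the interior of $I^a$ and equal to $1$ near $I$. Write $\kappa Jf=\p_yF_1+hF_2$, with $\rho^{1/2}F_i$ bounded in $L^2$ and supported over $\operatorname{supp}\kappa$. Let $v^e=-\mathcal G_x(x,hy;h)$, with $\mathcal G$ from \eqref{form}. Solve the forward parabolic equations
\[
(\p_x+v^e\p_y-\p_y^2)V_i=(1-\theta(y))F_i
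\]
over $I^a$, with zero initial and boundary values. The $V_i$ are bounded in $H^2_y$.

Put $\omega=\p_yV_1+hV_2$, and solve $\Delta\phi_1=\kappa\omega/J$ with $\phi_1|_{y=0}=0$. The energy estimate bounds $\nabla\phi_1$, and the equation then bounds $\phi_1$ in $\X$. Over $I$,
\[
JL\phi_1=(\psi^a_y\p_x-\psi^a_x\p_y-\Delta)\omega+(\phi_{1y}\p_x-\phi_{1x}\p_y)(J\Delta\psi^a).
\]
Insert \eqref{form}. The terms $h\mathcal G_Y\omega_x$, $h^2\omega_{xx}$ and $v^e_y\p_yV_1$ are $O(h)$ in $\Y$. The terms containing $\Sigma$ or $\theta F_i$ decrease rapidly in $y$. So the no-slip function $\phi_2=\phi_1-\phi_{1y}(x,0)\,y\theta$ satisfies
\[
L\phi_2=f-\p_yF+O(h)\quad\text{in }\Y,\qquad F\text{ bounded in }\cT .
\]

Let $\phi_3$ be the lift of the pair given by Proposition \ref{linPr} for $F$. The operator $L-\p_y\cP$ contains at most three $y$-derivatives, and its coefficients are $O(h\la y\ra)$. It therefore sends $\f-uA$ to $O(h)$ in $\cT$. For the other term of \eqref{lift} we use \eqref{LH} and \eqref{Taylor}. We obtain $L\phi_3=\p_yF+O(h)$ in $\Y$. Take $\phi=\phi_2+\phi_3$.
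\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
Choose $I\Subset I_1\Subset I^a$. We first solve over $I_1$, for $\|f\|_{\Y^{-1}}=1$.

Fold all coefficients at a point $x_i\in I_1$. By \eqref{lower}, the operator $\p_x^{-1}(L_0+\cB)\p_x-L_0$ is bounded from $\cE$ to $\Y$, uniformly in $\ell$. By a Neumann series, Lemma \ref{local} therefore holds for $\p_x^{-1}(L_0+\cB)\p_x$ at some small scale $\ell_i$. We take $T/\ell_i$ to be an odd integer, so that functions of scale $\ell_i$ also have scale $T$.

Cover $I_1$ by finitely many intervals $|x-x_i|<\ell_i$, with a subordinate partition of unity $\zeta_i$. These are now fixed. Let $f_i$ have scale $\ell_i$ and agree with $f$ near $\operatorname{supp}\zeta_i$. Solve the local problem with source $\p_x^{-1}f_i$, and apply $\p_x$ to the solution. We obtain $z_i=(\f_i,h|D|A_i)$ with
\[
(L_0+\cB)z_i=f_i,\qquad\p_y\f_i|_{y=0}+\tau^\sharp A_i=0,\qquad\|z_i\|_{\X^{-1}}+h\|A_i\|\lesssim1 .
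\]
The slip $\pi_i=(\tau-\tau^\sharp)A_i$ is $O(h^{-1})$ in every Sobolev norm. The function
\[
\phi'=\sum_i\big(\zeta_i\f_i+uS_y(\zeta_iA_i)-\zeta_i\pi_i\,y\theta\big)
\]
satisfies the no-slip condition. By \eqref{split}, over $I_1$,
\[
L\phi'=f+\sum_i\mathcal C_iz_i-\sum_iL(\zeta_i\pi_i\,y\theta),
\]
where $\mathcal C_i$ is the commutator with $\zeta_i$.

We have $\|\mathcal C_iz\|_{\Y^s}\le C_s\cE_s(z)$ for every $s$. For the terms in $\f$ this follows from Leibniz' rule. For $\p_x(e[h|D|S_y,\zeta_i]A)$ it holds because the symbol of $h|D|S_y$ is $h$-Lipschitz. The other terms in $A$ are bounded as in \eqref{lower}.

Apply Lemma \ref{tail} to $\p_x^{-1}z_i$. For a fixed large $R$, the sum $\sum\mathcal C_i\Pi_Rz_i$ has norm at most $1/4$ in $\Y^{-1}$. All remaining errors are $O(h^{-1})$ in every $\Y^s$. Two applications of Lemma \ref{smooth} reduce them to $O(h)$. For small $h$ the total error is then at most $1/2$ in $\Y^{-1}$. Iterating, we get an exact no-slip solution of $L\phi=f$ over $I_1$, with
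\[
\|\phi\|_{\X^{-1}}\lesssim h^{-2}\|f\|_{\Y^{-1}} .
\]

Now let $f\in L^2(\Omega)$, extended by zero. Then $\|f\|_{\Y^{-1}}\lesssim h^{-1}\|f\|$. Let $\kappa(x)$ be a cutoff supported in $I_1$. The function $|D|^{-1}(\kappa\phi)$ lies in $H^2_0$, and by \eqref{L} its bi-Laplacian lies in $H^{-1}$. So it lies in $H^3$, and $\kappa\phi\in H^2_0$. Two more applications of elliptic regularity, on smaller intervals, give $\phi\in H^4(\Omega)$. Returning to the variable $Y=hy$ shows that each step costs a fixed power of $h$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $I\Subset I'\Subset I^a\subset I_*$. Over $I'$ we have $\cN(\psi^a+\phi)=\cN(\psi^a)+L\phi+\mathcal Q(\phi,\phi)$, where
\[
\mathcal Q(\phi,\phi')=J^{-1}(\phi_y\p_x-\phi_x\p_y)(J\Delta\phi'),\qquad\|\mathcal Q(\phi,\phi')\|_{L^2}\lesssim\|\phi\|_{H^4}\|\phi'\|_{H^4}.
\]
Let $E$ be the right inverse of Proposition \ref{Prop} over $I'$, and take $r>2N_0$. For small $h$, the map
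\[
\phi\mapsto-E\big(\cN(\psi^a)+\mathcal Q(\phi,\phi)\big)
\]
is a contraction on a ball of radius $Ch^{r-N_0}$ in $H^4$. Its fixed point gives a solution $\psi=\psi^a+\phi$ of \eqref{NSpsi}.

By elliptic regularity $\phi$ is smooth over $I$, and $\|\phi\|_{H^N(\Omega)}\lesssim h^{r-C_N}$ with $C_N$ independent of $r$. We take $r>2N+C_N$. The bound on $\psi_y-u$ follows from Lemma \ref{approx}. So does \eqref{rate}, since $|\U^\e-\psi_y\U^e|=h|\psi_x||\U^e|$.
\end{proof}

For Theorem \ref{bubbles} we need the following fact, proved in Appendix B.

\begin{proposition}\label{example}
For every $N$ there are a wall, an outer flow and a solution of \eqref{Pr} satisfying \eqref{H}, such that $\tau$ has exactly $2N$ zeros, all simple, and is positive near the ends of $I_*$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{bubbles}]
Apply Theorem \ref{main} to this layer, with all zeros $x_1<\dots<x_{2N}$ inside $I$. Since $\psi_{yy}(\cdot,0)=\tau+O(h)$ in $C^1$, the zeros persist and move by $O(h)$.

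For $x_{2j-1}<x<x_{2j}$, the function $\psi^0(x,\cdot)$ first decreases and then increases. It has one positive zero, which is simple. Near the wall,
\[
\psi^0/y^2=\tau/2+u_{yy}(x,0)\,y/6+O(y^2).
\]
So $\psi^0/y^2$ vanishes transversally on an arc which meets the wall transversally at $x_{2j-1}$ and $x_{2j}$. As $\psi/y^2=\psi^0/y^2+O(h)$ in $C^1$, this arc persists as a streamline $\psi=0$.

We have $\psi<0$ in the enclosed region and $\psi=0$ on its boundary. By Sard's theorem, almost every level set there consists of closed streamlines. The statements on height and speed follow from $Y=hy$ and \eqref{rate}.
\end{proof}

\appendix
\section{The linearized Prandtl equations}

In this appendix $h=0$. Put
\[
\cI z=u\f_y-u_y\f-(u^2-1)P,\qquad[F]_s=\|\rho^{1/2}\p_x^sF\| .
\]
Then $\cR z=\p_y\cI z$ and $\|\p_yF\|_{\Y^s}=[F]_s$. Consider the antiperiodic problem of scale $\ell$
\begin{equation}\label{A1}
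\p_x\cI z-\f_{yyy}+c_1\f_{yy}+c_2\f_y+c_3\f+c_4P=F,\qquad\f(x,0)=\f(x,y_0)=0,
\end{equation}
with one of the two side conditions
\[
\text{(D)}\quad P=0,\qquad\qquad\text{(I)}\quad g=\f_y|_{y=0}=0 .
\]
The operator $\cP(\f,P)$ has the form \eqref{A1}. In (I) the pressure is unknown, as in the inverse method of \cite{CM}. We assume that the coefficients are smooth and $\pi\ell$-periodic, that $u-1,c_3,c_4\in\cS$, and that $c_1,c_2$ have bounded derivatives.

\begin{lemma}\label{locPr}
Suppose that $u(x,\cdot)\in\cU$, and that $|u_x|_*$, $|c_1|$, $|c_2|$, $|c_3|_*$, $|c_4|_*$ are at most $K$. Let $\ell\le\ell(K,\cU)$. For $F\in\cT$, each of the two problems has a unique solution with $P$ smooth and $\f_y,\f_{yy},\f_{yyy}\in\cT$. It depends continuously on $F$, and
\begin{equation}\label{A2}
\|z\|_{\X^s}+[\cI z]_{s+1}\le C_s[F]_s\qquad(s\ge0).
\end{equation}
For folded coefficients, \eqref{A2} also holds for any given $s<0$ if $\ell$ is small enough.
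\end{lemma}

\begin{proof}
\emph{The basic estimate.} First let all $c_j=0$. Put
\[
\xi=y-\int_{y_0}^{\max(y,y_0)}u^{-2},\qquad\chi=M\f-2g+2P(mu_y-\tau\xi).
\]
Again $\chi=\chi_y=0$ on the wall, and \eqref{v} holds with the same proof.

Let $\mathcal A_{x,x'}(z,z')=-\int\cI z\,\p_y\chi(z')\,dy$, where $\cI$ uses the profile at $x$ and $\chi$ uses the profile at $x'$. Integration by parts shows that $|\mathcal A_{x,x'}(z,z')|\lesssim\cE(z)\cE(z')$, and that $\mathcal A$ is Lipschitz in $(x,x')$ for this norm.

The form $\mathcal A_{x,x}$ is symmetric. Indeed, $\int\cR\f\,M\f'$ is symmetric because $nu-mu_{yy}$ does not depend on $y$, and $\int\cR\f=0$. This settles (D). For (I), the condition $\f'(y_0)=0$ gives $\int\xi\,\cR\f'=2\int u_y\f'$. Hence, by \eqref{M},
\[
-\int e\,M\f'=2\int(mu_y-\tau\xi)\,\cR\f',
\]
which is the symmetry of the cross terms.

It follows that $\la\p_x\cI z,\chi_y\ra=O(\cE^2)$, and so $\|z\|_\X\lesssim[F]_0+\cE$. We conclude as in Lemma \ref{local}, applying Lemma \ref{Ray} at each $x$:
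\[
\|z\|_\X\le C[F]_0,\qquad\cE(z)\le\delta[F]_0\quad\text{for }\ell\le\ell(\delta,K,\cU).
\]
The second bound absorbs the terms with $c_j$. For folds it also absorbs the commutator produced by conjugation with $\p_x^s$, which is at most $C_s\cE$ by \eqref{fold}. This proves the last assertion.

\emph{Higher derivatives.} Let $K_i$ be $1$ plus the size of the $x$-derivatives of order at most $i$ of $u_x$ and the $c_j$, in the norms of the hypothesis. Differentiating \eqref{A1} $s$ times gives
\[
\|z\|_{\X^s}\le C_s\Big([F]_s+\cE_s(z)+\sum_{i=1}^sK_i\|z\|_{\X^{s-i}}\Big).
\]
By Lemma \ref{Ray}, $\cE_s(z)\le\delta\|z\|_{\X^s}+C_\delta[\cI\p_x^sz]_0$. The last term is bounded through the equation differentiated $s-1$ times. Thus, without decreasing $\ell$,
\begin{equation}\label{A3}
\|z\|_{\X^s}\le C_s\Big([F]_s+\sum_{i=1}^sK_i\|z\|_{\X^{s-i}}\Big).
\end{equation}
Together with the equation this gives \eqref{A2}.

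\emph{Existence.} Replace $\p_x$ everywhere by the centred difference $\p^\nu$ of step $\nu=\pi\ell/(2j)$, $j\in\mathbb N$. It is skew, and its symbol has modulus at least $2/(\pi\ell)$ on antiperiodic functions. All estimates above hold uniformly in $\nu$, and they hold on each orbit $x+\nu\mathbb Z$.

On an orbit, and with $c_j=0$, the problem is a finite system of ordinary differential equations for $\f_y\in H^2$ and $P$. Up to compact terms it is the Dirichlet problem for $\p^\nu-\p_y^2$, so its index is zero. Uniqueness gives existence for $F\in L^2$, and then for $[F]_0<\infty$ by density. The $c_j$ are restored by a Neumann series. We then let $\nu\to0$.

\emph{Decay.} Let $V$ be $\f_y$ cut off to a region $y\ge y_1$ where $|u-1|$ is small. Then
\[
\p_x(uV)-V_{yy}+c_1V_y+c_2V=G,
\]
with $G$ rapidly decreasing. On antiperiodic functions,
\[
\|V_x\|+\|V_{yy}\|+\ell^{-1/2}(\|V_y\|+\|V\|)\lesssim\|V_x-V_{yy}\| .
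\]
This absorbs the other terms. It also absorbs conjugation by any bounded weight $\varpi(y)$ with $|(\log\varpi)'|,|(\log\varpi)''|\le1$. Let $\varpi$ increase to $(j+y)^j$, and argue by induction for the $x$-derivatives.
\end{proof}

We use two known uniqueness theorems.
\begin{itemize}
\item[(U1)] \cite{ESS} A smooth bounded function on $[0,t_0]\times[0,\infty)$ which satisfies $|q_t+q_{\eta\eta}|\le C(|q|+|q_\eta|)$ and $q(0,\cdot)=0$ vanishes identically. No boundary condition is needed.
\item[(U2)] \cite{EF} Suppose a smooth solution of a nondegenerate parabolic equation with smooth coefficients in an open set vanishes near a point. Then it vanishes on the component of the time slice through that point.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{linPr}]
Let $\mathcal V\subset\cT$ be the space of those $F$ for which the problem can be solved over $I$ with some control.

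\emph{Step 1: $\mathcal V$ has finite codimension.} For $y\ge y_0$, the right side of \eqref{quot} is uniformly forward parabolic in $V$. Given $F$, solve it there with source $F$ and zero data, over an interval slightly larger than $I$. Cut off $V$ near $y=y_0$ and in $x$, and put $E_\infty F=u\int_0^yV$. Over $I$ we get
\[
\cP E_\infty F=F-R_\infty F,
\]
where $R_\infty F$ vanishes for $y\ge y_0+1$. The operator $R_\infty$ is bounded for each norm $[\cdot]_s$, $s\ge0$, and preserves $H^1_y$ regularity. Weighted parabolic estimates show that $E_\infty$ preserves rapid decay.

Next take a partition of unity $\zeta_i$ near $I$, and solve the folded problems (D) with source $F$, localized as in Section 3. Call the solutions $\f_i$, and let $g=\sum\zeta_i\p_y\f_i|_{y=0}$. By \eqref{H}, $\tau$ has finitely many zeros near $I$, of order at most some $s_0$. Let $\pi$ be the Hermite interpolant of $g$ at these zeros, times a fixed cutoff. Then $A=(\pi-g)/\tau$ is smooth when $g$ is. The function
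\[
E_1F=\sum\zeta_i\f_i+uA-\pi\,y\theta
\]
satisfies the no-slip condition. Since $\cP(uA)=0$, we have over $I$
\[
\cP E_1F=F+R_1F,\qquad R_1F=\sum\zeta_i'\,\cI\f_i-\cP(\pi\,y\theta).
\]
Hence $\cP(E_1-E_\infty R_1)=1+R_\infty R_1$ over $I$.

Let $\mathcal F^s$ be the space of $F$ with $[F]_s<\infty$ which vanish for $y\ge y_0+1$. By \eqref{A2}, for $s\ge s_0$ the operator $R_\infty R_1$ maps $\mathcal F^s$ into $\mathcal F^{s+1}\cap H^s_xH^1_y$. So $1+R_\infty R_1$ is Fredholm on $\mathcal F^{s_0}$, and its solutions are smooth in $x$ when the data are. It follows that $\mathcal V$ contains the common kernel of finitely many functionals, continuous for $[\cdot]_{s_0}$. On this kernel we have a continuous linear solution operator.

It now suffices to show that $\mathcal V=\cT$. Let $q$ be a combination of these functionals which annihilates $\mathcal V$. Then $q$ is supported over $I$, and $\rho^{-1/2}q\in H^{-s_0}_xL^2_y$. We prove that $q=0$.

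\emph{Step 2: $q$ is smooth.} The distribution $\mu:P\mapsto\la q,\cP(0,P)\ra$ is supported in $I$. It annihilates $|D|a$ for every control $a$. So the harmonic function $e^{-|D|Y}\mu$ has zero Cauchy data on an interval, and $\mu=0$. Thus $q$ annihilates $\cP(\f,P)$ for all no-slip $\f$ and \emph{all} smooth $P$.

Let $z$ solve a folded problem (I) with source $F$, and let $\zeta(x)$ be supported where the fold is the identity. Then $\cP(\zeta z)=\zeta F+\zeta'\cI z$. If $q$ is continuous for $[\cdot]_s$, then by \eqref{A2}
\[
|\la q,\zeta F\ra|=|\la q,\zeta'\cI z\ra|\lesssim[F]_{s-1}.
\]
By induction $\rho^{-1/2}q\in H^\infty_xL^2_y$. The equation $\cP^*q=0$ expresses $q_{yyy}$ through lower $y$-derivatives, so $q\in H^\infty$. The weight forces $q(x,0)=0$.

\emph{Step 3: $q=0$ where $u\ge0$.} Test with $u\int_0^yV$, $V\in C_c^\infty$. By \eqref{quot} and \eqref{Pr},
\[
\mathcal Dq:=u^2q_x+uq_{yy}+(uv-u_y)q_y-b(1+u^2)q=0 .
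\]
For $y\ge y_0$ use the variable $\eta=\int_{y_0}^y\sqrt u$. Since $q$ vanishes to the left of $I$, (U1) gives $q=0$ for $y\ge y_0$. By admissibility, each slice of $\{u>0\}$ is a half-line. So (U2) gives $q=0$ on $\{u>0\}$, and by continuity on $\{u\ge0\}$.

\emph{Step 4: $q=0$ in the backflow.} Let $B$ be the compact set $\{x\in I,\ u/y\le0\}$, and let $w=e^{\lambda x-\beta u}$. Then
\[
\mathcal Dw/w=\lambda u^2+\beta u_y^2-b+O_\beta(|u|).
\]
The points of $B$ with $u=u_y=0$ are wall points of type (b). There $-b=u_{yy}>0$. Choosing first $\beta$ and then $\lambda$ large, we get $\mathcal Dw>0$ on $B$.

Suppose $q/w$ has a positive maximum $c$. It is attained where $u<0$. At that point $\mathcal D(q-cw)=u\,(q-cw)_{yy}\ge0$, whereas $\mathcal D(q-cw)=-c\,\mathcal Dw<0$. The same argument applies to $-q$. So $q=0$.

Finally, if $F\in\cS$, the equation gives all $y$-derivatives of $\f$ by induction.
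\end{proof}

\section{Prandtl layers with bubbles}

We use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}. Let $\mathfrak F$ be a smooth tame map between tame Fr\'echet spaces. Suppose that near a point its derivatives are bijective, and that their inverses form a continuous tame family. Then $\mathfrak F$ has a smooth tame local inverse.

\begin{proof}[Proof of Proposition \ref{example}]
\emph{Step 1: formal solutions.} Fix distinct $X_1,\dots,X_{2N}\in(-\frac12,\frac12)$, and put $\tau_\delta(x)=\prod(x-\delta X_j)$. For $b=-1$, equation \eqref{Pr} reads
\[
\psi_{yyy}=\psi_y\psi_{xy}-\psi_x\psi_{yy}+1-\psi_y^2 .
\]
The Cauchy--Kovalevskaya theorem gives a solution $\psi^c_\delta$, analytic in $(x,y,\delta)$ near the origin, with data $(\psi,\psi_y,\psi_{yy})=(0,0,\tau_\delta)$ at $y=0$. We have $\p_y\psi_0^c(0,y)=y^2/2+O(y^3)$. For a small fixed $y_1$, set
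\[
U_\delta(y)=\theta(y/y_1)\,\p_y\psi^c_\delta(0,y)+1-\theta(y/y_1).
\]
Then $U_0$ is of type (b), and $U_\delta>0$ for $y\ge y_1/2$ when $\delta$ is small.

Seek a series $\sum x^j\Psi_j(y)$ with $\Psi_0=\int_0^yU_\delta$. The equation gives $U_\delta^2(\Psi_{j+1}/U_\delta)'$ in terms of $\Psi_0,\dots,\Psi_j$. So the Taylor coefficients of $\psi_\delta^c$ extend from $[0,y_1]$ to all $y$, with $\Psi_j'=0$ for $j\ge1$ and $y\ge2y_1$.

Borel's lemma gives $\psi^f_\delta$, smooth in $(x,y,\delta)$, which equals $\psi^c_\delta$ near the wall and has $\p_y\psi^f_\delta=1$ for $y\ge2y_1$. Its residual $r_\delta$ in \eqref{Pr} vanishes for $y\ge2y_1$ and is flat at $x=0$. Therefore $\theta(x/\delta)r_\delta=O(\delta^\infty)$ in $C^\infty$.

\emph{Step 2: removing the residual.} Let $\bar u,\bar v,\bar c$ be the folds at $0$ of $\p_y\psi_0^f$, $-\p_x\psi_0^f$ and $\p_x\p_y\psi_0^f$. Let $\eta(x)$ be smooth, antiperiodic of scale $\ell$, and equal to $1$ on $[-\ell,\ell]$. For antiperiodic $z=(\f,P)$, put $\tilde u=\bar u+\eta\f_y$ and
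\[
\mathfrak F_1(z)=\tilde u\f_{xy}-\tilde u_y\f_x+\bar c\f_y+\bar v\f_{yy}-\f_{yyy}-(\bar u+\tilde u)\f_y-(\tilde u^2-1)P_x .
\]
This function is antiperiodic. For $|x|\le\ell$, the residual of $\psi_0^f+\f$ in \eqref{Pr} with $b=-1-P_x$ is $r_0+\mathfrak F_1(z)$.

Let $\mathbf F=\{F:e^yF\in H^\infty\}$. Let $\mathbf E$ be the space of no-slip pairs with $\f_y\in\mathbf F$ and $P\in H^\infty$. Graded by Sobolev norms, these are tame spaces, and
\[
\mathfrak F(z)=\big(\mathfrak F_1(z),\f(\cdot,y_0)\big)
\]
is a smooth tame map from $\mathbf E$ to $\mathbf F\times H^\infty$.

Fix a small $\ell$. For $z$ near $0$, inverting $\mathfrak F'(z)$ is problem (I) with profile $\tilde u$, once a function with the prescribed value at $y_0$ has been subtracted. Lemma \ref{locPr} solves it uniquely. By interpolation $K_iK_j\lesssim K_{i+j}$, so \eqref{A3} gives tame estimates for the $x$-derivatives of the solution.

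The decay argument with weight $e^{y/2}$ shows that the stream function of the solution is bounded. The same argument then applies with weight $e^y$. Its $x$-differentiated form is again a recursion of type \eqref{A3}. The $y$-derivatives follow from the equation and the Moser product estimates. So the family of inverses is tame, and the resolvent identity shows that it is continuous. Hence $\mathfrak F$ has a smooth tame inverse near $0$.

Let $z_\delta=(\f_\delta,0)$, where $\f_\delta$ is $\psi^f_\delta-\psi_0^f$, cut off outside $[-\ell,\ell]$ and extended antiperiodically. Then $z_\delta\to0$ in $\mathbf E$. Put
\[
z=\mathfrak F^{-1}\big(\mathfrak F(z_\delta)-(\theta(x/\delta)r_\delta,0)\big)=z_\delta+O(\delta^\infty).
\]
Then $\psi^0=\psi_0^f+\f$ solves \eqref{Pr} exactly over $I_*=(-\delta,\delta)$, with $b=-1-P_x$. Its profiles lie in $\cU$, and its wall shear is $\tau_\delta+O(\delta^\infty)$ in $C^1$. For a small fixed $\delta$ it therefore satisfies \eqref{H} and has exactly $2N$ zeros of $\tau$, all simple.

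\emph{Step 3: the wall.} Let $\Lambda$ be holomorphic in $Y>0$ and smooth up to $Y=0$, with $\operatorname{Re}\Lambda(x)=\int_0^xb$ for $|x|\le\ell$. Let $Z$ be a primitive of $e^{-\Lambda}$. Since $b$ is bounded in $C^\infty$ uniformly in $\delta$, the map $Z$ is injective on $I_*\times[0,Y_0]$ for small $\delta$ and $Y_0$. Take $\Gamma=Z(I_*)$, and let $\U^e$ be the flow with complex potential $Z^{-1}$. Then $J=e^{2\operatorname{Re}\Lambda}$, so $\frac12\p_x\log J(x,0)=b$.
\end{proof}

\end{document}
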